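\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{\bf Example}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Nm}{\mathrm{N}}

\begin{document}

\title{On half-factorial orders in quadratic number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a quadratic number field contains infinitely many half-factorial orders if and only if it has class number at most two and a unit of norm $-1$. This confirms a conjecture of Coykendall without assuming the Generalized Riemann Hypothesis.
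\end{abstract}

\maketitle

\section{Introduction}\label{1}

An atomic domain is half-factorial if any two factorizations of an element into atoms have the same length. For rings of integers this property is completely understood: by a theorem of Carlitz \cite{Ca60}, it holds if and only if the class number is at most two. For non-maximal orders it depends, in addition, on the conductor and on the units. Half-factorial orders were characterized by Halter-Koch \cite{HK83} in the quadratic case and by Rago \cite{Ra23} in arbitrary degree. These criteria decide the question for a given order. They do not tell how many half-factorial orders a field contains, because the condition on the units is a primitive root condition.

Coykendall \cite{Co01} proved that $\Z[\sqrt{-3}]$ is the only non-maximal half-factorial order in an imaginary quadratic field. He conjectured that there are infinitely many half-factorial real quadratic orders and, more strongly, that infinitely many of them lie in $\Q(\sqrt2)$. Pollack \cite{Po24} proved the first conjecture by an argument which does not single out a field, and he proved the second one under the Generalized Riemann Hypothesis (GRH).

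In this paper we remove GRH and determine all quadratic fields for which the statement of the second conjecture holds. For a quadratic number field $K$ and $f\in\mathbb N$, let $\OO_f=\Z+f\OO_K$ be the order of conductor $f$. Densities of sets of primes are taken relative to the set of all primes. Our main result reads as follows.

\begin{theorem}\label{theorem 1.1}
Let $K$ be a quadratic number field.
\begin{enumerate}
\item[\textnormal{1.}] The following conditions are equivalent.
\begin{enumerate}
\item[\textnormal{(a)}] $K$ contains infinitely many half-factorial orders.
\item[\textnormal{(b)}] The set of primes $p$ for which $\OO_p$ is half-factorial has positive lower density.
\item[\textnormal{(c)}] $|{\rm Pic}(\OO_K)|\le2$, and $\OO_K$ has a unit of norm $-1$.
\end{enumerate}
\item[\textnormal{2.}] If these conditions hold, then the number of $f\le x$ for which $\OO_f$ is half-factorial has order of magnitude $x/\log x$.
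\end{enumerate}
In particular, $\Z[p\sqrt2]$ is half-factorial for a positive proportion of all primes $p$.
\end{theorem}

We derive it from a form of Artin's primitive root conjecture for inert primes.

\begin{theorem}\label{theorem 1.2}
Let $K\ne\Q(\sqrt{-3})$ be a quadratic number field and let $m\in\mathbb N$ be odd. Let $0\ne\alpha\in\OO_K$ be such that $\alpha/\overline\alpha$ is not a root of unity and neither $\Nm(\alpha)$ nor $-3\Nm(\alpha)$ is a square in $\Z$. Then the set of inert primes $p$ such that $\gcd(p+1,m)=1$ and $\alpha$ generates $(\OO_K/p\OO_K)^\times/\F_p^\times$ has positive lower density.
\end{theorem}

For all but finitely many of these primes, the first term of the Lucas sequence $(\alpha^n-\overline\alpha^n)/(\alpha-\overline\alpha)$, $n\ge1$, that is divisible by $p$ has index $p+1$. This applies, for example, to the Fibonacci numbers. Results of this type were known under GRH (\cite{Ro00,Ch02}), by the method of Hooley \cite{Ho67}.

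The closest unconditional result is the recent theorem of OpenAI \cite{OA26b} that every integer other than $-1$ or a square is a primitive root modulo $\gg x/(\log x)^2$ primes up to $x$. Its proof has two parts. The first is a zero-free half-plane for Hecke $L$-functions. We quote it as Theorem~\ref{theorem 2.2}, and it is our only input from an unrefereed source. The second is a construction of primes with a prescribed factorization of $p-1$, based on a bilinear estimate from \cite{OA26a}. For inert primes one has to control $p+1$ instead, and we prove a suitable estimate in full (Theorem~\ref{theorem 3.1}).

The framework for this estimate is the determinant method of \cite{OA26a}, which has precedents in \cite{He-Ra21}. We take from it the use of small marked prime divisors, the passage to a determinant equation and its major and minor arcs, the padding by lists of primes, and the averaging over primitive vectors. The method has been carried over to other shifts in \cite{TC26}, so we claim no priority for changing the shift. Our proof differs on the minor arcs, where two applications of the matrix Chernoff inequality replace the expansion of signed moments in \cite{OA26a}. The use of matrix concentration for matrices indexed by lists is familiar from Kikuchi matrices (\cite{W-A-M19,G-K-M22}). The major arcs are treated as in \cite{Ma-Ra16}, and the final step follows \cite{Ho67,OA26b}.

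Section~\ref{2} collects the tools. Sections~\ref{3} and~\ref{4} contain the bilinear estimate, and in Section~\ref{5} we use it to produce a positive proportion of primes $p$ for which $p+1$ has a convenient shape. In Section~\ref{6} we prove Theorems~\ref{theorem 1.1} and~\ref{theorem 1.2}, and we exhibit a field with infinitely many orders of minimal distance two.

\section{Preliminaries on orders, $L$-functions, and matrices}\label{2}

\subsection{\bf Orders.}
Let $K$ be a quadratic number field with discriminant $d_K$ and norm $\Nm$. Halter-Koch's criterion is the following (\cite[Theorem 3.7.15]{Ge-HK06}).

\begin{proposition}\label{proposition 2.1}
For $f\ge2$, the order $\OO_f$ is half-factorial if and only if $|{\rm Pic}(\OO_K)|\le 2$, $\OO_K=\OO_K^\times\OO_f$, and $f$ is a prime or twice an odd prime.
\end{proposition}

For an inert prime $p$, let $G_p$ be the group of elements of norm one in $\OO_K/p\OO_K$. It is cyclic of order $p+1$, and $y\mapsto y/\overline y=y^{1-p}$ induces an isomorphism $(\OO_K/p\OO_K)^\times/\F_p^\times\to G_p$. Every $\gamma\in K$ of norm one has a residue class in $G_p$. We denote by $i_p(\gamma)$ the index of the subgroup generated by this class.

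\subsection{\bf Hecke $L$-functions.}
The next result is \cite[Theorem 1.2]{OA26b}. It will be used only in Lemma~\ref{lemma 6.1}.

\begin{theorem}\label{theorem 2.2}
Let $F$ be a cyclotomic field containing the twelfth roots of unity. Then no $L$-function of a Hecke character of $F$ of finite order has a zero with ${\rm Re}\,s>1-10^{-6}$.
\end{theorem}

\subsection{\bf Dirichlet polynomials.}
Throughout, $x$ is large, $L=\log x$, $\e(t)=\exp(2\pi it)$, and $n\sim N$ means $N<n\le2N$. The letters $p,q,\ell$ denote primes. We write $\tau,\tau_3$ for the divisor functions, and we use their standard moment bounds without comment. Exponents written as $O(1)$ are absolute. An integer is called {\it rough} if it has no prime factor up to
\[
Z=\exp(L^{1/4}),
\]
and $\mu^*$ denotes the M\"obius function restricted to rough integers. For the classical results used below we refer to \cite{Iw-Ko04}.

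\begin{lemma}\label{lemma 2.3}
Let $E>0$ be fixed.
\begin{enumerate}
\item[\textnormal{1.}] If $y\ge x^{1/20}$, $|\nu|\le x^2$, and $\chi$ is a Dirichlet character of modulus at most $L^E$, then $\sum_{m\le y}\mu^*(m)\chi(m)m^{i\nu}\ll_E y(\log y)^{-E}$.
\item[\textnormal{2.}] Let $\exp((\log L)^2)\le Y\le x$, $N\ge x^{1/20}$, and $|\gamma_q|,|\beta_n|\le1$. Let $\mathcal U\subset[-x^2,x^2]$ be a $1$-spaced set on which $|\sum_{q\sim Y}\gamma_qq^{i\nu}|\ge YL^{-E}$. Then $\sum_{\nu\in\mathcal U}|\sum_{n\sim N}\beta_nn^{i\nu}|^2\ll_E N^2L$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. With $\mu$ in place of $\mu^*$, and for all $y\ge x^{1/40}$, this is the classical consequence of the Vinogradov--Korobov region and Siegel's theorem. Now $\mu^*$ is the convolution of $\mu$ with the indicator function of the integers $d$ having no prime factor above $Z$. For $d\le\sqrt y$ we apply the classical bound, losing a factor $\sum 1/d\ll L$. By Rankin's trick, the terms with $d>\sqrt y$ contribute $\ll yL\exp(-\log y/(2\log Z))$.

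2. By \cite[Lemma 8]{Ma-Ra16}, we have $|\mathcal U|\le\exp(O_E(L\log L/\log Y))=x^{o(1)}$. Van der Corput's estimates give $\sum_{n\sim N}n^{i\nu}\ll N/(1+|\nu|)+N^{1-c_0}$ for $|\nu|\le2x^2$, with an absolute $c_0>0$. By duality, the sum in question is at most
\[
2N\max_{\nu\in\mathcal U}\sum_{\nu'\in\mathcal U}\Big|\sum_{n\sim N}n^{i(\nu-\nu')}\Big|\ll N\big(NL+|\mathcal U|N^{1-c_0}\big)\ll_E N^2L.\qedhere
\]
\end{proof}

\subsection{\bf Matrices.}
Norms of vectors are Euclidean, and norms of matrices are operator norms. By Schur's test, $\|B\|^2$ is at most the largest absolute row sum of $B$ times the largest absolute column sum. We need the following case of the matrix Chernoff inequality (\cite[Theorem 1.1]{Tr12}), also for $n=1$.

\begin{lemma}\label{lemma 2.4}
Let $W_1,\ldots,W_j$ be independent random positive semidefinite $n\times n$ matrices of norm at most $\Theta$. Then $\|\sum_i W_i\|\le8\|\sum_i\mathbb EW_i\|+\Theta L$ with probability at least $1-n\exp(-L)$.
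\end{lemma}

\section{A bilinear estimate}\label{3}

This section and the next one are devoted to Theorem~\ref{theorem 3.1}. We set $r=200$,
\[
I_0=\big(\exp((\log L)^2),\exp(2(\log L)^2)\big],\quad\text{and}\quad I_i=\big(L^{20\cdot2^i},L^{40\cdot2^i}\big]\quad\text{for }1\le i\le r.
\]
These intervals are disjoint, and $\sum_{q\in I_i}1/q=\log2+o(1)$ for each of them. For $0\le i\le r$, let $(Y_i,2Y_i]\subset I_i$ and let $\mathcal S_i$ be a set of at least $L$ primes in $(Y_i,2Y_i]$. We put
\[
\mathcal C=\{q_1\cdots q_r\mid q_i\in\mathcal S_i\},\quad\mathcal A=\{cq\mid c\in\mathcal C,\,q\in\mathcal S_0\},\quad C=Y_1\cdots Y_r,\quad A=2^{r+1}CY_0.
\]
Thus $C=L^{O(1)}$, whereas $Y_0$ and $A$ exceed every fixed power of $L$. Every $a\in\mathcal A$ satisfies $A\ll a\le A$, and $2A<Z$.

\begin{theorem}\label{theorem 3.1}
Let $M,N\ge x^{1/20}$ with $MN\asymp x$. Let $\alpha_m=\mu^*(m)$ for $m\sim M$, and let $\beta_n\in[-1,1]$ be supported on the rough integers $n\sim N$. Then
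\[
\sum_{h\in\mathbb N}\Big|\sum_{a\in\mathcal A}\ \sum_{\substack{m\sim M,\ n\sim N\\ mn+1=ah}}\alpha_m\beta_n\Big|\ll xL^{-4}.
\]
\end{theorem}

We start with a reduction. Let $f(j)=\sum_{mn=j}\alpha_m\beta_n$. Only $h\ll x/A$ occur, so by the Cauchy--Schwarz inequality it suffices to prove
\begin{equation}\label{equation 1}
\sum_{a,a'\in\mathcal A}\sum_hf(a'h-1)f(ah-1)\ll AxL^{-8}.
\end{equation}
For a given $a$ there are $O(AL^{-40})$ elements $a'$ not coprime to $a$. Such pairs therefore contribute $\ll AL^{-40}\sum_{j\ll x}\tau(j)^2\tau(j+1)\ll AxL^{-31}$. For coprime $a,a'$, the equations $mn+1=a'h$ and $m'n'+1=ah$ have a solution $h$ if and only if
\[
amn-a'm'n'=a'-a.
\]
Write $a=cq$ and $a'=c'q'$. In a uniformly random partition $\mathcal S_0=\mathcal S\uplus\mathcal S'$, two distinct primes satisfy $q\in\mathcal S$, $q'\in\mathcal S'$ with probability $1/4$. Hence we may fix such a partition and restrict to $q\in\mathcal S$, $q'\in\mathcal S'$. For a function $\kappa$ on $\Z^2$, let
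\[
\Sigma(\kappa)=\sum_{\substack{c,c'\in\mathcal C\\ \gcd(c,c')=1}}\ \sum_{\substack{q\in\mathcal S\\ q'\in\mathcal S'}}\ \sum_{\substack{m,m'\sim M\\ n,n'\sim N}}\alpha_m\beta_n\alpha_{m'}\beta_{n'}\,\kappa(amn-a'm'n',\,a'-a).
\]

Let $Q=C^4$, let $\mathfrak M\subset\R/\Z$ be the set of points within $2Q/A$ of a fraction with denominator at most $Q$, and let $\mathfrak m$ be its complement. Fix a smooth $\psi\colon\R\to[0,1]$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. We define
\[
\kappa_{\mathfrak M}(t,t')=\psi(t/A)\int_{\mathfrak M}\e(\theta(t-t'))\,d\theta
\]
and $\kappa_{\mathfrak m}$ in the same way. If $|t'|\le A$, then $\kappa_{\mathfrak M}(t,t')+\kappa_{\mathfrak m}(t,t')$ is the indicator of $t=t'$. Moreover,
\begin{equation}\label{equation 2}
|\kappa_{\mathfrak m}|\le1\quad\text{and}\quad|\kappa_{\mathfrak M}|\le{\rm meas}(\mathfrak M)\le L^{O(1)}/A.
\end{equation}
So \eqref{equation 1} will follow once both $\Sigma(\kappa_{\mathfrak M})$ and $\Sigma(\kappa_{\mathfrak m})$ are $O(AxL^{-8})$.

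\begin{proposition}\label{proposition 3.2}
We have $\Sigma(\kappa_{\mathfrak M})\ll AxL^{-8}$.
\end{proposition}

\begin{proof}
Fix $c,c'$ and $\theta=b/d+\xi/A$ with $d\le Q$ and $|\xi|\le2Q$. Put $\psi_\xi(y)=\psi(y)\e(\xi y)$ and
\[
G(j)=\e(bj/d)\sum_{cqmn=j,\ q\in\mathcal S}\e(\theta cq)\alpha_m\beta_n,
\]
and define $G'$ in the same way with $c'$ and $\mathcal S'$. Both are supported on $j\asymp Ax$ and bounded by $\tau_3$, whence $\|G\|^2,\|G'\|^2\ll AxL^8$. Since $|\mathcal C|^2\,{\rm meas}(\mathfrak M)\le L^{O(1)}/A$, it suffices to show that, for every $E$,
\begin{equation}\label{equation 3}
\sum_{j,j'}G(j)\overline{G'(j')}\,\psi_\xi\Big(\frac{j-j'}A\Big)\ll_EA^2xL^{-E}.
\end{equation}

Let $H=xL^{E_1}$ with $E_1$ large in terms of $E$, and let $G_H(y)$ be the sum of $G(j)$ over $y<j\le y\exp(1/H)$. For each $j$, the corresponding $y$ have measure $1/H$ with respect to $dy/y$, and they satisfy $|j-y|\ll AL^{-E_1}$. As $\psi_\xi'\ll Q$, the left side of \eqref{equation 3} equals
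\[
H\int_0^\infty G_H(y)\sum_{j'}\overline{G'(j')}\,\psi_\xi\Big(\frac{y-j'}A\Big)\frac{dy}y+O\big(QL^{-E_1}A\|G\|\|G'\|\big).
\]
The error term is acceptable. The square of the absolute value of the sum over $j'$ has integral $\ll A\|G'\|^2/x\ll A^2L^8$. By Plancherel's theorem,
\[
H^2\int_0^\infty|G_H(y)|^2\frac{dy}y\ll\int_\R\Big|\sum_jG(j)j^{i\nu}\Big|^2\min\Big\{1,\frac{H^2}{\nu^2}\Big\}d\nu.
\]
Thus it remains to bound the last integral by $A^2x^2$ times an arbitrary negative power of $L$.

Since $qmn$ is coprime to $d$, the factor $\e(bcqmn/d)$ is a linear combination of at most $Q$ characters $\chi(qmn)$ modulo $d$, with coefficients of absolute value at most one. So we may replace $\sum_jG(j)j^{i\nu}$ by $F_0(\nu)F_1(\nu)F_2(\nu)$, where
\[
F_0=\sum_{q\in\mathcal S}\e(\theta cq)\chi(q)q^{i\nu},\quad F_1=\sum_{m\sim M}\alpha_m\chi(m)m^{i\nu},\quad F_2=\sum_{n\sim N}\beta_n\chi(n)n^{i\nu}.
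\]
The mean value theorem gives $\int_{-y}^y|F_1F_2|^2\ll(y+x)xL^3$ for all $y>0$. Hence the $\nu$ with $|\nu|>x^2$ or $|F_0(\nu)|<Y_0L^{-E_2}$ contribute
\[
\ll Y_0^2\big(xL^{2E_1+3}+x^2L^{E_1+3-2E_2}\big),
\]
which is acceptable for large $E_2$. On the remaining set, $F_1\ll_{E_3} ML^{-E_3}$ for every $E_3$ by Lemma~\ref{lemma 2.3}.1. The integral of $|F_2|^2$ over this set is at most its sum over two $1$-spaced subsets, which is $O(N^2L)$ by Lemma~\ref{lemma 2.3}.2. The contribution is $\ll Y_0^2x^2L^{1-2E_3}$, as required.
\end{proof}

\section{The minor arcs}\label{4}

Here we bound $\Sigma(\kappa_{\mathfrak m})$. We use only that $\alpha$ and $\beta$ are bounded by one and supported on rough integers, so by symmetry we may suppose that $M\le N$. We first study a random matrix, and then show that it describes $\Sigma(\kappa_{\mathfrak m})$ locally. Set
\[
J=\lfloor L^{1/10}\rfloor,\qquad R=\exp(L^{1/8}),\qquad k=\lfloor L^{1/5}\rfloor.
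\]
Let $\mathcal L$ be the set of squarefree integers composed of exactly $J$ primes from each of $\mathcal S_1,\ldots,\mathcal S_r$. Then $TA\le R^{o(1)}$ for all $T\in\mathcal L$. We call $T,T'\in\mathcal L$ {\it adjacent} if $T=Dc$ and $T'=Dc'$ with $D=\gcd(T,T')$ and $c,c'\in\mathcal C$. Each $T$ is adjacent to at most $J^rC=L^{O(1)}$ elements.

An {\it index} is a triple $s=(z,T,q)$ with $z\in\Z^2$ primitive, $T\in\mathcal L$, and $q\in\mathcal S_0$. We call $q$ its {\it label}. The index is a row if $q\in\mathcal S$ and a column if $q\in\mathcal S'$. For a row $s=(z,T,q)$ and a column $s'=(z',T',q')$, let
\[
\mathcal K(s,s')=\kappa_{\mathfrak m}\big(\det(z,z')/D,\ c'q'-cq\big)
\]
if $T,T'$ are adjacent and $D\mid\det(z,z')$, and let $\mathcal K(s,s')=0$ otherwise. This matrix is invariant under ${\rm SL}_2(\Z)$. We have $\mathcal K=\mathcal K^\sharp-\mathcal K^\flat$, where $\mathcal K^\flat$ is defined like $\mathcal K$ with $\kappa_{\mathfrak M}$, and $\mathcal K^\sharp$ is the indicator of the condition
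\begin{equation}\label{equation 4}
T,T'\text{ are adjacent}\quad\text{and}\quad\det(z,z')=T'q'-Tq.
\end{equation}
The same superscripts will be used for submatrices.

Let $\rho\in[0,1)$ and $\lambda(y)=y_1+\rho y_2$ for $y\in\R^2$, so that
\begin{equation}\label{equation 5}
\det(z,y)=\lambda(z)y_2-\lambda(y)z_2.
\end{equation}
Let $\Omega_\rho$ be the set of indices with $|z_2|\le8R$ and $1/3\le\lambda(z)\le3$. Clearly, $|\Omega_\rho|\le R^2$. For such $z$, the parallelogram
\[
\mathcal B(z,D)=\{y\in\R^2\mid|\lambda(y)|\le1,\ |\det(z,y)|\le DA\}
\]
has area $\asymp DA$. We call $(z,T,q)\in\Omega_\rho$ {\it good} if there is no nonzero $y\in\Z^2\cap A^{-2/3}\mathcal B(z,T)$ with $T\mid\det(z,y)$.

A {\it configuration} $\Gamma$ assigns to every $q\in\mathcal S_0\cup\ldots\cup\mathcal S_r$ one of the $q+1$ sublattices $\Gamma_q\subset\Z^2$ of index $q$. For a squarefree product $D$ of such primes, $\Gamma_D=\bigcap_{q\mid D}\Gamma_q$ has index $D$. An index $(z,T,q)$ is {\it active} if $z\in\Gamma_{Tq}$. We consider the following submatrices of $\mathcal K$.
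\begin{itemize}
\item $B$ is formed by the indices in $\Omega_\rho$ with $z\in\Gamma_T$. It does not depend on the $\Gamma_q$ with $q\in\mathcal S_0$.
\item $X$ is formed by the active indices in $\Omega_\rho$.
\item $B^\circ$ and $X^\circ$ are formed by the good indices of $B$ and of $X$.
\end{itemize}

\begin{lemma}\label{lemma 4.1}
Let $s$ be a row of $B$ and $q'\in\mathcal S'$. The following statements hold for every configuration, and \textnormal{1.--3.} also hold with rows and columns interchanged.
\begin{enumerate}
\item[\textnormal{1.}] The sum of $|B^\sharp(s,s')|+|B^\flat(s,s')|$ over all $s'$ with label $q'$ is at most $L^{O(1)}$.
\item[\textnormal{2.}] If $s$ is good, then $\sum_{s'}B^\sharp(s,s')\ll J^rY_0$.
\item[\textnormal{3.}] If $s$ is good and $s'$ runs over the active columns with label $q'$, then $\sum_{s'}B^\sharp(s,s')\le1$ and $\sum_{s'}|B^\flat(s,s')|\le A^{-1/5}$.
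\item[\textnormal{4.}] $\|B^\circ\|\le Y_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s=(z,T,q)$.

1. Two vectors $z'$ with the same value of $\det(z,z')$ differ by an integer multiple of $z$, so each value occurs $O(1)$ times. For a given $T'$, one value is possible in $B^\sharp$ and $O(A)$ values are possible in $B^\flat$. Now use \eqref{equation 2}.

\smallskip
Before we continue, suppose that $s$ is good and that $D\mid T$ with $T/D\le L^{O(1)}$. Then
\begin{equation}\label{equation 6}
\Gamma_D\cap A^{-3/4}\mathcal B(z,D)=\{0\}.
\end{equation}
Indeed, if $y$ lies in this intersection, then $(T/D)y\in\Gamma_T\cap A^{-2/3}\mathcal B(z,T)$, and the determinant of two vectors of $\Gamma_T$ is divisible by $T$. By \eqref{equation 6} and Minkowski's second theorem, a coset of a sublattice of index $j$ in $\Gamma_D$ has
\begin{equation}\label{equation 7}
O(A/j+A^{3/4})
\end{equation}
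points in $3\mathcal B(z,D)$. This set contains $z'$ whenever $B^\sharp(s,s')$ or $B^\flat(s,s')$ is nonzero and $D=\gcd(T,T')$.

\smallskip
2. There are $J^r$ choices for $c$ and at most $C$ choices for $c'$. Fix them. By \eqref{equation 4}, $z'$ determines $q'$, and $\det(z,z')\equiv-Tq\bmod c'$. Modulo each prime factor of $c'$, the vector $z'$ lies on a prescribed line, and the linear form $\det(z,\cdot)$ has a prescribed nonzero value at $z'$. Hence $z'$ is determined modulo $c'$, and it lies in one coset of $c'\Gamma_D$. By \eqref{equation 7}, there are $\ll A/C^2+A^{3/4}\ll Y_0/C$ such vectors.

\smallskip
3. Let $(z',T',q')$ and $(z'',T'',q')$ be active and satisfy \eqref{equation 4}. The argument just given shows that $z'\equiv z''\bmod q'$. Put $D=\gcd(T,T',T'')$ and $y=(z'-z'')/q'$. Then $y\in\Gamma_D$, $|\lambda(y)|\le3/Y_0$, and $|\det(z,y)|=|T'-T''|\le DL^{O(1)}$. So $y=0$ by \eqref{equation 6}, and then $T'=T''$.

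For $B^\flat$, fix $T'$ and let $D=\gcd(T,T')$. By \eqref{equation 7}, there are $O(A^{3/4})$ relevant vectors $z'\in\Gamma_{Dq'}$. By \eqref{equation 2}, the total sum is at most $A^{-1/4}L^{O(1)}\le A^{-1/5}$.

\smallskip
4. We write $B^\circ$ as a sum of at most $C^2$ matrices, according to $(c,c')$. Each of them is block diagonal with respect to $D$. Fix $c,c',D$, and put $t=\det(z,z')/D$. The bilinear form of the block, evaluated at functions $\phi(z,q)$ and $\phi'(z',q')$, is
\[
\int_{\mathfrak m}\sum_{z,z'}\psi(t/A)\e(\theta t)\Big(\sum_q\phi(z,q)\e(\theta cq)\Big)\Big(\sum_{q'}\phi'(z',q')\e(-\theta c'q')\Big)d\theta.
\]
Goodness does not depend on the label. By Parseval's identity, the norm of the block is at most $\sup_{\theta\in\mathfrak m}\|W_\theta\|$, where $W_\theta=(\psi(t/A)\e(\theta t))_{z,z'}$.

By \eqref{equation 5}, an entry of $W_\theta$ vanishes unless $z_2/\lambda(z)$ and $z_2'/\lambda(z')$ differ by at most $18DA$. Cut $\R$ into intervals of this length. At the cost of a factor $3$, we may restrict the rows to one interval, and the columns to the same or a neighboring interval. If $z^*$ is one of these rows, then all vectors involved lie in $\Gamma_D\cap O(1)\mathcal B(z^*,D)$. By \eqref{equation 6}, the successive minima of $\Gamma_D$ with respect to $\mathcal B(z^*,D)$ are at least $A^{-3/4}$, and their product is $\asymp1/A$. Thus, in a reduced basis of $\Gamma_D$, the vectors have coordinates $(y_1,y_2)$ with $|y_i|\le H_i$, where
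\[
H_1H_2\ll A\quad\text{and}\quad 1\le H_1,H_2\ll A^{3/4}.
\]
In these coordinates, $t=\pm(y_1y_2'-y_2y_1')$.

We insert $\psi(t/A)=\int\widehat\psi(\xi)\e(\xi t/A)\,d\xi$. The range $|\xi|>Q$ contributes $O(A/Q)$ to the norm, by the decay of $\widehat\psi$. Let $|\xi|\le Q$ and $\theta'=\theta+\xi/A$. There is a reduced fraction $b/d$ with $d\le A/Q$ and $|\theta'-b/d|\le Q/(dA)$, and $d>Q$ because $\theta\in\mathfrak m$. The matrix $(\e(\theta't))$ is a submatrix of the tensor product of $(\e(\pm\theta'y_1y_2'))$ and $(\e(\mp\theta'y_2y_1'))$. By Vinogradov's bilinear estimate (\cite[Section 13.4]{Iw-Ko04}), each of these two matrices has squared norm
\[
\ll(H_1H_2/d+H_1+H_2+d)L\ll AL/Q.
\]
Therefore $\|B^\circ\|\ll C^2AL/Q\ll Y_0L/C$, and $L/C=o(1)$.
\end{proof}

\begin{proposition}\label{proposition 4.2}
Let $\rho$ be fixed, and let the $\Gamma_q$ be independent and uniformly distributed. There are $\Theta^\circ\asymp(LJ^r)^{1/2}$ and $1\le\Theta\le L^{O(1)}$, independent of $\rho$, such that $\|X^\circ\|\le\Theta^\circ$ and $\|X\|\le\Theta$ with probability at least $1-\exp(-L/2)$.
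\end{proposition}

\begin{proof}
We condition on the $\Gamma_q$ with $q\notin\mathcal S_0$, so that $B$ is fixed. For $q\in\mathcal S_0$, let $P_q$ be the projection onto the active indices with label $q$. The $P_q$ are independent, and an index of $B$ is active with probability at most $1/Y_0$. Put $P=\sum_{q\in\mathcal S}P_q$ and $P'=\sum_{q'\in\mathcal S'}P_{q'}$.

We split row and column sums according to labels and apply Lemma~\ref{lemma 2.4} with $n=1$. By Lemma~\ref{lemma 4.1}.1--3, the following statements hold outside a set of probability $O(R^2\exp(-L))$.
\begin{enumerate}
\item[(i)] In every row and every column of $B$, the sum of $|B^\sharp|+|B^\flat|$ over the active indices of the other kind is at most $L^{O(1)}$.
\item[(ii)] In every good column, the sum of $B^\sharp$ over the active rows is $\ll J^r+L\ll J^r$.
\end{enumerate}
The bound for $\|X\|$ follows from (i) and Schur's test.

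Let $q\in\mathcal S$. By Lemma~\ref{lemma 4.1}, the matrix $P_qB^{\circ\sharp}$ has row sums $O(J^rY_0)$ and column sums at most $1$. The matrix $P_qB^{\circ\flat}$ has absolute row sums at most $Y_0L^{O(1)}$ and absolute column sums at most $A^{-1/5}$. Hence $\|P_qB^\circ\|^2\ll J^rY_0$ in every configuration. Lemmas~\ref{lemma 2.4} and~\ref{lemma 4.1}.4 yield
\begin{equation}\label{equation 8}
\|PB^\circ\|^2=\Big\|\sum_{q\in\mathcal S}(B^\circ)^*P_qB^\circ\Big\|\ll\frac{\|B^\circ\|^2}{Y_0}+LJ^rY_0\ll LJ^rY_0,
\end{equation}
outside a set of probability $R^2\exp(-L)$.

Now fix the $\Gamma_q$ with $q\in\mathcal S$ such that \eqref{equation 8}, (ii), and the column part of (i) hold. Let $q'\in\mathcal S'$. For every choice of $\Gamma_{q'}$, the matrix $PB^{\circ\sharp}P_{q'}$ has row sums at most $1$ and column sums $O(J^r)$. For $PB^{\circ\flat}P_{q'}$ the corresponding bounds are $A^{-1/5}$ and $L^{O(1)}$. Hence $\|PB^\circ P_{q'}\|^2\ll J^r$, and a second application of Lemma~\ref{lemma 2.4} gives
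\[
\|X^\circ\|^2=\|PB^\circ P'\|^2=\Big\|\sum_{q'\in\mathcal S'}PB^\circ P_{q'}(B^\circ)^*P\Big\|\ll\frac{\|PB^\circ\|^2}{Y_0}+LJ^r\ll LJ^r,
\]
outside a set of probability $R^2\exp(-L)$.
\end{proof}

We pass to arithmetic configurations. A {\it root} is a pair $(u,v)$ of coprime integers with $M<u\le RM$ and $v\sim N$. It determines a matrix, a parameter, and a configuration by
\[
g=\begin{pmatrix}u&u'\\ v&v'\end{pmatrix}\in{\rm SL}_2(\Z),\quad0\le u'<u,\qquad\rho=\frac{u'}u,\qquad\Gamma_q=\{z\mid uz_1+u'z_2\equiv0\bmod q\}.
\]

\begin{lemma}\label{lemma 4.3}
All but $O(xR^{-10})$ roots satisfy $\|X^\circ\|\le2\Theta^\circ$ and $\|X\|\le2\Theta$.
\end{lemma}

\begin{proof}
CLAIM: Let $I\subset[0,1)$ be an interval and $S\le R^{2k}$ a squarefree product of primes from $\mathcal S_0\cup\ldots\cup\mathcal S_r$. The number of roots with $\rho\in I$ and with prescribed $\Gamma_q$ for all $q\mid S$ is
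\[
\frac6{\pi^2}(R-1)MN\,|I|\prod_{q\mid S}\frac1{q+1}+O(x^{0.99}).
\]

Note that $S=x^{o(1)}$. The roots correspond to the triples $(u,u',v)$ with $u'v\equiv-1\bmod u$. The conditions on the $\Gamma_q$ allow $\prod_{q\mid S}(q-1)$ primitive classes of $(u,u')$ modulo $S$. Fix one of them, and fix $u$. Let $\mathcal V$ be the set of $u'\in uI$ that lie in the given class and are coprime to $u$. We detect the class by additive characters, complete the sum, and apply Weil's bound. This gives
\[
\sum_{u'\in\mathcal V}\e(j\overline{u'}/u)\ll_\varepsilon\gcd(j,u)^{1/2}u^{1/2+\varepsilon},
\]
where $\overline{u'}$ is the inverse modulo $u$. Detecting $v\equiv-\overline{u'}\bmod u$ by additive characters, we find $N|\mathcal V|/u+O_\varepsilon(u^{1/2+\varepsilon})$ pairs $(u',v)$. Moreover,
\[
|\mathcal V|=\frac{u|I|}S\sum_{d\mid u,\ \gcd(d,S)=1}\frac{\mu(d)}d+O(\tau(u)).
\]
Summation over $u$ in its class yields
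\[
\frac{(R-1)MN|I|}{S^2}\prod_{p\nmid S}(1-p^{-2})+O_\varepsilon\big(NL^2+(RM)^{3/2+\varepsilon}\big).
\]
Since $N\ll x^{19/20}$ and $M\ll x^{1/2}$, the claim follows by summing over the classes.

\smallskip
By \eqref{equation 5}, the set $\Omega_\rho$ and its good subset are determined by comparing $y_1+\rho y_2$ with $1/3$, $3$, and $\pm A^{-2/3}$ for integers $y_1,y_2\ll R$. So $[0,1)$ is a disjoint union of $O(R^2)$ intervals on which both sets are constant.

On such an interval, ${\rm tr}\,(X^\circ(X^\circ)^*)^k$ is a sum over at most $R^{4k}$ closed walks of length $2k$. Each term is a constant of absolute value at most one, multiplied by the indicator that all indices of the walk are active. This event either is impossible or prescribes $\Gamma_q$ for the primes dividing some $S\le R^{2k}$. By the claim, we may therefore replace the sum over the roots by an expectation. By Proposition~\ref{proposition 4.2},
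\[
\sum_{\rm roots}\|X^\circ\|^{2k}\le\sum_{\rm roots}{\rm tr}\,(X^\circ(X^\circ)^*)^k\ll Rx\big(R^2(\Theta^\circ)^{2k}+R^{4k}\exp(-L/2)\big)+R^{4k+2}x^{0.99}.
\]
As $R^k=x^{o(1)}$, the right side is $O(R^3x(\Theta^\circ)^{2k})$. Hence $\|X^\circ\|>2\Theta^\circ$ for $\ll4^{-k}R^3x\ll xR^{-10}$ roots. The same argument applies to $X$.
\end{proof}

\begin{proposition}\label{proposition 4.4}
We have $\Sigma(\kappa_{\mathfrak m})\ll AxL^{-8}$.
\end{proposition}

\begin{proof}
Put $t=amn-a'm'n'$. If a nonzero term of $\Sigma(\kappa_{\mathfrak m})$ has $\gcd(m,n')>1$ or $\gcd(m',n)>1$, then $t$ is divisible by a prime larger than $Z>2A$, whence $t=0$. There are $\ll\sum_{j\ll Ax}\tau_3(j)^2\ll AxL^8$ terms with $t=0$. Each of them is at most $L^{O(1)}/A$ in absolute value, because $a\ne a'$. So we may discard the terms in question.

Define a function $\phi$ on the rows by $\phi((Tqm,n'),T,q)=\alpha_m\beta_{n'}$ for $m\sim M$ and $n'\sim N$, and by zero elsewhere. Define $\phi'$ on the columns in the same way. Since $\beta$ is supported on rough integers, primitivity of the vector amounts to $\gcd(m,n')=1$. If $T=Dc$ and $T'=Dc'$, then
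\[
\det\big((Tqm,n'),(T'q'm',n)\big)=Dt.
\]
Every coprime pair $(c,c')$ arises from exactly $\Pi=\prod_{i=1}^r\binom{|\mathcal S_i|-2}{J-1}$ adjacent pairs $(T,T')$. Hence
\begin{equation}\label{equation 9}
\Sigma(\kappa_{\mathfrak m})=\Pi^{-1}\sum_{s,s'}\phi(s)\mathcal K(s,s')\phi'(s')+O(xL^{O(1)}).
\end{equation}
We record that $\|\phi\|^2,\|\phi'\|^2\ll|\mathcal L|Y_0x$ and
\[
\frac{|\mathcal L|}\Pi=\prod_{i=1}^r\frac{|\mathcal S_i|(|\mathcal S_i|-1)}{J(|\mathcal S_i|-J)}\ll\frac C{J^r}.
\]

Call a triple $(q,m,n')$ {\it bad} if $n'\mid qmy+j$ for some integers $1\le y\le3A^{-2/3}N$ and $|j|\le A^{1/3}$. The number of bad triples is at most
\[
\sum_{|j|\le A^{1/3}}\ \sum_{M<i\ll A^{-2/3}Y_0x}\tau_3(i)\tau(i+j)\le A^{-1/3}Y_0xL^{O(1)}.
\]
Thus the parts $\phi_{\rm bad}$, $\phi'_{\rm bad}$ of $\phi$, $\phi'$ coming from bad triples have squared norm at most $A^{-1/3}L^{O(1)}|\mathcal L|Y_0x$.

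In a nonzero term of \eqref{equation 9}, the slopes $Tqm/n'$ and $T'q'm'/n$ differ by at most $R/N^2$. Cut $\R$ into intervals $I$ of this length, and let $I^+$ be the union of $I$ and its two neighbors. If $I$ contains the slope of a row in the support of $\phi$, choose one such row. Its vector $(u,v)$ is a root, and distinct intervals give distinct roots. Let $g,\rho,\Gamma$ belong to this root.

\smallskip
CLAIM: Let $(\mathbf v,T,q)$, with $\mathbf v=(Tqm,n')$, lie in the support of $\phi$ or $\phi'$ and have slope in $I^+$. Put $z=g^{-1}\mathbf v$. Then $(z,T,q)$ is an active index in $\Omega_\rho$, and it is good unless $(q,m,n')$ is bad.

We have $|z_2|=|\det((u,v),\mathbf v)|\le8R$. The second coordinate of $gy$ is $v\lambda(y)+y_2/u$ for every $y$, and therefore $1/3\le\lambda(z)\le3$. The index is active because $uz_1+u'z_2=Tqm$. Suppose that it is not good, with witness $y$, and let $gy=(w_1,w_2)$. Since $y_2\ll R$, we get $|w_2|\le3A^{-2/3}N$. Furthermore, $Tqmw_2-n'w_1=Tj$ with $|j|\le A^{1/3}$. As $\gcd(T,n')=1$, it follows that $n'\mid qmw_2-j$. If $w_2=0$, then $j=0$ and $y=0$, which is excluded. So, after a change of sign if necessary, we see that $(q,m,n')$ is bad. This proves the claim.

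\smallskip
By the claim and the invariance of $\mathcal K$, the rows with slope in $I$ contribute to the sum in \eqref{equation 9} at most
\[
\|X^\circ\|\,\|\phi|_I\|\,\|\phi'|_{I^+}\|+\|X\|\big(\|\phi_{\rm bad}|_I\|\,\|\phi'|_{I^+}\|+\|\phi|_I\|\,\|\phi'_{\rm bad}|_{I^+}\|\big),
\]
and trivially at most $R^4$. We use the trivial bound for the exceptional roots of Lemma~\ref{lemma 4.3}, and the Cauchy--Schwarz inequality for all other $I$. This gives
\[
\Sigma(\kappa_{\mathfrak m})\ll\big(\Theta^\circ+\Theta A^{-1/6}L^{O(1)}\big)\frac{|\mathcal L|}\Pi Y_0x+xL^{O(1)}\ll AxL^{1/2}J^{-r/2}\ll AxL^{-9}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem 3.1}]
Propositions~\ref{proposition 3.2} and~\ref{proposition 4.4} imply \eqref{equation 1}.
\end{proof}

\section{Primes $p$ with a large prime factor of $p+1$}\label{5}

We now combine Theorem~\ref{theorem 3.1} with the Bombieri--Vinogradov theorem. Let $k_0\in\mathbb N$ be even, let $u_0\in\mathbb N$ be coprime to $k_0$, and let $b$ be the largest divisor of $u_0+1$ whose prime factors divide $k_0$. Put $\delta=10^{-7}$. In this section, implied constants may depend on $k_0$ and $u_0$, but not on $w$.

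\begin{proposition}\label{proposition 5.1}
Let $w\ge k_0$, and let $x$ be sufficiently large in terms of $k_0$, $u_0$, and $w$. There are $\gg x/(L\log w)$ primes $p\asymp x$ with $p\equiv u_0\bmod k_0$ and
\[
p+1=bj\ell,
\]
where $\ell$ is prime, $j\le x^\delta$, and $j$ has no prime factor up to $w$.
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the set of $e\le x^{\delta/2}$ with no prime factor in $[1,w]\cup I_0\cup\ldots\cup I_r$. Then
\[
\sum_{e\in\mathcal E}\frac1e\ge\prod_{q\in[1,w]\cup I_0\cup\ldots\cup I_r}\Big(1-\frac1q\Big)\sum_{e\le x^{\delta/2}}\frac1e\gg\frac L{\log w}.
\]
Let $Y_0,\ldots,Y_r$ be powers of two with $(Y_i,2Y_i]\subset I_i$. There are $(\log L)^{O(1)}$ such tuples. For each of them, let $\mathcal S_i$ be the set of primes $q\sim Y_i$ with $q\equiv1\bmod k_0$, and let $\mathcal N$ be the set of integers
\[
n=bae\ell-1\quad\text{with}\quad a\in\mathcal A,\quad e\in\mathcal E,\quad\ell\sim\frac x{Ae},\quad e\ell\equiv\frac{u_0+1}b\bmod k_0.
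\]
Every such $n$ satisfies $n\asymp x$ and $n\equiv u_0\bmod k_0$, and it determines $a,e,\ell$ and the tuple $(Y_i)$. By the prime number theorem for the modulus $k_0$, we have $|\mathcal N|\asymp\frac{x|\mathcal A|}{AL}\sum_{e\in\mathcal E}1/e$, and the sum of $|\mathcal A|/A$ over all tuples is $\gg1$. So the disjoint sets $\mathcal N$ have $\gg x/\log w$ elements in total. Proper prime powers are negligible, and hence it suffices to prove, for each tuple,
\begin{equation}\label{equation 10}
\sum_{n\in\mathcal N}\Lambda(n)\ge c_1|\mathcal N|-O(xL^{-2})
\end{equation}
with a constant $c_1>0$. Let $\mathcal N^*$ be the set of rough elements of $\mathcal N$, let $\mathcal N^*_d(y)$ be the number of $n\in\mathcal N^*$ with $n\le y$ and $d\mid n$, and put $V=\prod_{q\le Z}(1-1/q)$.

\smallskip
CLAIM: We have $|\mathcal N^*|\ge c_1V|\mathcal N|-O(xL^{-10})$ and, uniformly in $y$,
\[
\sum_{d\le x^{1/10},\ d\text{ rough}}\Big|\mathcal N^*_d(y)-\frac{\mathcal N^*_1(y)}d\Big|\ll xL^{-10}.
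\]

Fix $a$ and $e$, and put $H=x/(Ae)\ge x^{0.99}$. Then $\ell$ runs over the primes of a reduced class modulo $k_0$ in a subinterval of $(H,2H]$. Let $\mathcal X$ be the integral of $1/(\varphi(k_0)\log t)$ over this subinterval. Every $n$ is coprime to $k_0ae$. If $d$ is coprime to $k_0ae$, then $d\mid n$ restricts $\ell$ to one reduced class modulo $k_0d$.

Let $d\le x^{1/10}$ be rough and coprime to $e$. By the fundamental lemma of the sieve with level $x^{1/10}$, the number of rough $n$ divisible by $d$ is
\[
\frac{\mathcal X}{\varphi(d)}\prod_{q\le Z,\ q\nmid k_0ae}\Big(1-\frac1{q-1}\Big)\big(1+O(\exp(-L^{1/2}))\big)
\]
plus remainder terms for the moduli $k_0dd'$, where $d'\le x^{1/10}$ is composed of primes up to $Z$. The pair $(d,d')$ is determined by $dd'$. So the Bombieri--Vinogradov theorem bounds the sum of all remainders by $O(HL^{-20})$. The product over $q$ is $\gg V$, because $k_0$ is even. For rough $d$ we have $d/\varphi(d)=1+O(L/Z)$, and the rough $d\le x$ not coprime to $e$ satisfy $\sum1/d\ll L^2/Z$. We compare with $d=1$ and sum over $a$ and $e$, noting that $\sum_{a,e}H\ll xL$. The claim follows.

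\smallskip
Let $U=x^{1/20}$. For $n\in\mathcal N^*$, Vaughan's identity reads
\[
\Lambda(n)=\sum_{\substack{d\mid n\\ d\le U}}\mu(d)\log\frac nd-\sum_{\substack{dd'\mid n\\ d,d'\le U}}\mu(d)\Lambda(d')+\sum_{\substack{mm'=n\\ m,m'>U}}\mu(m)\sum_{\substack{d\mid m'\\ d>U}}\Lambda(d),
\]
and all variables are rough. In the third term, the innermost sum is at most $2L$. We split $m,m'$ into $O(L)$ pairs of dyadic ranges and apply Theorem~\ref{theorem 3.1} with $h=be\ell$. The set of these $h$ does not depend on $a$. Hence the third term contributes $O(xL^{-2})$ to the sum over $\mathcal N^*$.

By the claim and partial summation, the first two terms contribute
\[
\sum_{n\in\mathcal N^*}\sum_{d\le U}\frac{\mu^*(d)}d\Big(\log\frac nd-\sum_{d'\le U,\ d'\text{ rough}}\frac{\Lambda(d')}{d'}\Big)+O(xL^{-8}).
\]
The series $\sum_d\mu^*(d)d^{-s}=\zeta(s)^{-1}\prod_{q\le Z}(1-q^{-s})^{-1}$ vanishes at $s=1$ and has derivative $1/V$ there. Estimating the tails by Lemma~\ref{lemma 2.3}.1, we obtain
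\[
\sum_{d\le U}\frac{\mu^*(d)}d\ll L^{-10}\quad\text{and}\quad-\sum_{d\le U}\frac{\mu^*(d)\log d}d=\frac1V+O(L^{-10}).
\]
Therefore $\sum_{n\in\mathcal N^*}\Lambda(n)=|\mathcal N^*|/V+O(xL^{-2})$. Since $1/V\ll L$, the claim gives \eqref{equation 10}.
\end{proof}

\section{Primitive roots and half-factorial orders}\label{6}

In this final section we prove the results stated in the introduction. Let $K$ be a quadratic number field, and let $\gamma\in K$ have norm one and not be a root of unity.

\begin{lemma}\label{lemma 6.1}
There is an $\ell_0$ such that, for all primes $\ell>\ell_0$ and all $y\ge2$, the number of inert primes $p\sim y$ with $\ell\mid i_p(\gamma)$ is
\[
\ll_\gamma\frac y{\ell^2\log y}+y^{1-10^{-6}}\log\ell.
\]
\end{lemma}

\begin{proof}
Choose $\ell_0>|d_K|$ such that $\gamma$ is not an $\ell$th power in $K$ for any $\ell>\ell_0$. Let $\vartheta^\ell=\gamma$, and let $\zeta$ be a primitive $\ell$th root of unity. Then $K(\zeta,\vartheta)$ has degree $2\ell(\ell-1)$, and it is Galois over $\Q$ because $\overline\gamma=\gamma^{-1}$.

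Let $D_\ell\in\Z[t]$ be the monic polynomial with $D_\ell(t+t^{-1})=t^\ell+t^{-\ell}$. The roots of $\Phi=D_\ell-(\gamma+\gamma^{-1})\in\Q[t]$ are the numbers $\zeta^j\vartheta+(\zeta^j\vartheta)^{-1}$. Let $F_\ell$ be its splitting field and $n=[F_\ell:\Q]$. Then $[F_\ell(\vartheta):F_\ell]\le2$. The roots with $j=\pm1$ give a linear system for $\zeta,\zeta^{-1}$ with determinant $\vartheta^2-\vartheta^{-2}\ne0$, so $F_\ell(\vartheta)=K(\zeta,\vartheta)$. Thus $n\asymp\ell^2$. Only $\ell$ and the primes in a finite set depending on $\gamma$ ramify in $F_\ell$. Hence $\log|d_{F_\ell}|\ll_\gamma n\log\ell$ by \cite[Proposition 6]{Se81}.

Let $p$ be inert with $\ell\mid i_p(\gamma)$. Then $\gamma$ has $\ell$ distinct $\ell$th roots in $G_p$. Their traces are roots of $\Phi$ in $\F_p$, and they are distinct unless $\gamma^2=1$ in $G_p$. Apart from finitely many $p$, which do not depend on $\ell$, Hensel's lemma shows that $p$ splits completely in $F_\ell$.

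Let $F$ be the field of $12\ell|d_K|$th roots of unity. It contains $K(\zeta)$, so $F(\vartheta)/F$ is cyclic. The Dedekind zeta function of $F(\vartheta)$ is therefore a product of $L$-functions of Hecke characters of $F$ of finite order. By Theorem~\ref{theorem 2.2}, it has no zero with ${\rm Re}\,s>1-10^{-6}$. Since $F(\vartheta)/F_\ell$ is Galois, the quotient $\zeta_{F(\vartheta)}/\zeta_{F_\ell}$ is entire by the Aramata--Brauer theorem. So $\zeta_{F_\ell}$ has no such zero either.

Fix a smooth function $\Psi\ge0$ with compact support in $(0,\infty)$ and $\Psi=1$ on $[1,2]$. The number of nontrivial zeros of $\zeta_{F_\ell}$ with imaginary part in $[t,t+1]$ is $\ll\log|d_{F_\ell}|+n\log(|t|+2)$, and the Mellin transform of $\Psi$ decays rapidly on vertical lines. Thus the explicit formula (\cite[Chapter 5]{Iw-Ko04}) gives
\[
\sum_{\mathfrak a}\Lambda_{F_\ell}(\mathfrak a)\Psi(\Nm(\mathfrak a)/y)\ll_\gamma y+y^{1-10^{-6}}n\log\ell,
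\]
where $\mathfrak a$ runs over the nonzero ideals of the ring of integers of $F_\ell$. Every completely split $p\sim y$ contributes at least $n\log y$ to the left side.
\end{proof}

\begin{proposition}\label{proposition 6.2}
Let $k_0$ be even and $u_0$ coprime to $k_0$, and suppose that all primes $p\equiv u_0\bmod k_0$ are inert in $K$. Then the set of these primes for which every prime factor of $i_p(\gamma)$ divides $k_0$ has positive lower density.
\end{proposition}

\begin{proof}
Let $w\ge\max\{k_0,\ell_0\}$, and consider the $\gg x/(L\log w)$ primes $p=bj\ell-1$ of Proposition~\ref{proposition 5.1}. A prime factor of $i_p(\gamma)$ that does not divide $k_0$ divides $j\ell$. We bound the number of $p$ for which there is such a factor.

\smallskip
CASE 1: $\ell\mid i_p(\gamma)$. Then the order $n$ of $\gamma$ in $G_p$ is at most $bx^\delta$, and $p$ divides the numerator of $\Nm(\gamma^n-1)\ne0$. This numerator has $O_\gamma(n)$ prime factors. So there are $O_\gamma(x^{2\delta})$ such primes $p$.

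\smallskip
CASE 2: $i_p(\gamma)$ has a prime factor in $(w,x^\delta]$. By Lemma~\ref{lemma 6.1}, there are $\ll_\gamma x/(wL)+x^{1-10^{-6}+\delta}L$ such primes $p$.

\smallskip
The implied constants do not depend on $w$. We fix $w$ so large that $1/w$ is small compared with $1/\log w$. Then $\gg x/L$ primes $p\asymp x$ remain for every large $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem 1.2}]
Put $\gamma=\alpha/\overline\alpha$ and $k_0=24m|d_K\Nm(\alpha)|$. Let $\chi_1,\chi_2,\chi_3$ be the characters modulo $k_0$ given by the Kronecker symbols of $d_K$, $\Nm(\alpha)$, and $-3$. By our assumptions, none of $\chi_1,\chi_2,\chi_1\chi_3,\chi_2\chi_3$ is trivial. Hence there is a $u_0$ with
\[
\chi_1(u_0)=\chi_2(u_0)=-1\quad\text{and}\quad\chi_3(u_0)=1.
\]
In particular, $u_0\equiv1\bmod3$. If a prime $q\ge5$ divides both $k_0$ and $u_0+1$, we multiply the $q$-component of $u_0$ by $4$. This does not change the three character values. So we may suppose that no odd prime divides both $k_0$ and $u_0+1$.

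Every prime $p\equiv u_0\bmod k_0$ is then inert and satisfies $\gcd(p+1,m)=1$. In $\OO_K/p\OO_K$ we have
\[
\gamma^{(p+1)/2}=\alpha^{(1-p^2)/2}=\Nm(\alpha)^{(1-p)/2}=-1,
\]
so $i_p(\gamma)$ is odd. Since $i_p(\gamma)\mid p+1$, it is coprime to $k_0$. By Proposition~\ref{proposition 6.2}, we have $i_p(\gamma)=1$ for a set of these primes of positive lower density. This means that $\alpha$ generates $(\OO_K/p\OO_K)^\times/\F_p^\times$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem 1.1}]
1. (c) $\Rightarrow$ (b) Let $\varepsilon$ be a unit of norm $-1$. Then $K$ is real, $\varepsilon/\overline\varepsilon=-\varepsilon^2$ is not a root of unity, and neither $-1$ nor $3$ is a square. By Theorem~\ref{theorem 1.2}, $\varepsilon$ generates $(\OO_K/p\OO_K)^\times/\F_p^\times$ for a set of inert primes $p$ of positive lower density. For such a prime and every $y\in\OO_K$, there is an $n\in\Z$ with $y\varepsilon^n\in\Z+p\OO_K=\OO_p$. Thus $\OO_K=\OO_K^\times\OO_p$, and $\OO_p$ is half-factorial by Proposition~\ref{proposition 2.1}.

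\smallskip
(b) $\Rightarrow$ (a) This is clear.

\smallskip
(a) $\Rightarrow$ (c) By Proposition~\ref{proposition 2.1}, we have $|{\rm Pic}(\OO_K)|\le2$, and there is a half-factorial order whose conductor has a prime factor $p\nmid2d_K$. Then $\OO_K=\OO_K^\times\OO_p$. Norms of elements of $\OO_p$ are squares modulo $p$, while the norm $\OO_K\to\F_p$ is surjective because $p$ is unramified. So some unit has a norm different from $1$.

\smallskip
2. The lower bound follows from (b), and the upper bound from the shape of the conductor in Proposition~\ref{proposition 2.1}.

\smallskip
Finally, $\Q(\sqrt2)$ has class number one, and $1+\sqrt2$ has norm $-1$.
\end{proof}

Theorem~\ref{theorem 1.2} also applies to orders that are not half-factorial. For such an order $\OO$, let $\min\Delta(\OO)$ be the least positive difference of two factorization lengths of one element. Quadratic orders with $\min\Delta(\OO)>1$ were characterized in \cite[Theorem 4.14]{B-G-R20} and studied further in \cite{Re23}.

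\begin{example}\label{example 6.3}
Let $K=\Q(\sqrt{10})$. Then $\min\Delta(\OO_{5p})=2$ for a set of primes $p$ of positive lower density.
\end{example}

\begin{proof}
The class number of $K$ is two, and the fundamental unit $\varepsilon=3+\sqrt{10}$ has norm $-1$. Let $p$ be one of the primes provided by Theorem~\ref{theorem 1.2} for $\alpha=\varepsilon$ and $m=5$. Then $\varepsilon^n\in\OO_p$ if and only if $p+1\mid n$, and $\varepsilon^n\in\OO_5$ if and only if $5\mid n$. So $(\OO_K^\times:\OO_{5p}^\times)=5(p+1)$, and the class number formula for orders gives $|{\rm Pic}(\OO_{5p})|=2$.

We use the following case of \cite[Proposition 4.19]{B-G-R20}. Let $K=\Q(\sqrt d)$ with $d>1$ squarefree, let $q\equiv1\bmod4$ be ramified with $(\frac{d/q}q)=-1$, and let $p$ be inert. If $|{\rm Pic}(\OO_{qp})|=|{\rm Pic}(\OO_K)|=2$, then $\min\Delta(\OO_{qp})=2$. Since $(\frac25)=-1$, this applies with $q=5$.
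\end{proof}

We close with comments on the scope of the results.

\begin{remark}\label{remark 6.4}
1. Theorem~\ref{theorem 1.1} gives the order of magnitude of the number of half-factorial orders, but not an asymptotic formula. The constants are ineffective, because Siegel's theorem is used.

2. In Theorem~\ref{theorem 1.2}, it is necessary that $\Nm(\alpha)$ is not a square. If $K=\Q(\sqrt{-3})$ or $-3\Nm(\alpha)$ is a square, then $3\mid p+1$ for all large primes in question, and a cubic residue condition has to be imposed as well. We have not treated these two cases. They do not arise in Theorem~\ref{theorem 1.1}.
\end{remark}

\end{document}
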